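\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{remark}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\BA}{\mathbb A}
\newcommand{\BB}{\mathbb B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}
\newcommand{\pd}{\partial}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Compressible viscous flows in convex domains]
{$L_1$ approach to compressible viscous flows in convex domains, and non-existence at re-entrant corners}
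\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC 2020: Primary 76N10; Secondary 35Q30, 35J57.}

\begin{abstract}
We prove that the compressible Navier--Stokes equations with the no-slip condition are locally well-posed, for large data of scaling critical regularity, in every bounded convex domain of $\R^N$. No smoothness of the boundary is assumed. The theorem holds in all uniformly semiconvex domains, which include the domains of Danchin--Tolksdorf and Kuo--Shibata. It rests on an $L_1$ maximal regularity estimate for the Lam\'e equations which holds separately at each point of the domain. We also prove that convexity cannot be dropped. In a planar domain with a re-entrant corner, for constant initial density and a generic smooth initial velocity, there is no weak solution whose density stays bounded and away from zero, however short the time interval. Hence a polygon admits a local theory with bounded density if and only if it is convex.
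\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\ne\R^N$ be a domain in $\R^N$, $N\ge2$. A barotropic viscous gas which sticks to the wall $\pd\Omega$ obeys
\begin{equation}\label{NS}
\left\{\begin{aligned}
\pd_t\rho+\dv(\rho u)&=0&&\text{in }\Omega\times(0,T),\\
\pd_t(\rho u)+\dv(\rho u\otimes u)-Lu+\nabla P(\rho)&=0&&\text{in }\Omega\times(0,T),\\
u|_{\pd\Omega}=0,\qquad(\rho,\rho u)|_{t=0}&=(\rho_0,m_0).
\end{aligned}\right.
\end{equation}
Here $L=\mu\Delta+(\mu+\nu)\nabla\dv$ with $\mu>0$ and $\mu+\nu>0$, and $P$ is any smooth function on $(0,\infty)$. The underlying linear problem is the Lam\'e system
\begin{equation}\label{Lin}
\rho_0\pd_tv-Lv=\dv F\ \text{ in }\Omega\times(0,T),\qquad v|_{\pd\Omega}=0,\qquad\rho_0v|_{t=0}=m_0.
\end{equation}

Danchin and Tolksdorf \cite{DT} solved \eqref{NS} locally in time, for large data of critical regularity, in smooth bounded domains. Kuo and Shibata \cite{KS} treated all domains with a compact $C^3$ boundary. These results leave out a cube, a finite cylinder and a channel with a step. We show that the first two behave like smooth domains and that the third does not. What matters is a one-sided condition on the boundary.

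\begin{dfn}\label{dom}
$\Omega$ is \emph{semiconvex} if there are $r_0,\Lambda>0$ with the following property. For each $x_0\in\pd\Omega$, after a rigid motion sending $x_0$ to $0$,
$$\Omega\cap B_{r_0}=\{x_N>h(x')\}\cap B_{r_0},$$
where $h(0)=0$, $h$ is $\Lambda$-Lipschitz, and $h(x')+\Lambda|x'|^2$ is convex for $|x'|<r_0$.
\end{dfn}

Every bounded convex domain is semiconvex. So are the half-space and all bounded or exterior $C^{1,1}$ domains.

\subsection{$L_1$ maximal regularity for the Lam\'e equations}
Fix $0<s<1/2$. For $x\in\Omega$ and $0<r\le1$ put
\begin{gather*}
\varpi_x(y,r)=r^{-s}(r+|y-x|)^{s-N}(1+|y-x|)^{-1},\\
|f|_x=\int_\Omega|f(y)|\varpi_x(y,1)\,dy+\iint_{\substack{y,z\in\Omega\\|y-z|<1}}\frac{|f(y)-f(z)|}{|y-z|^N}\,\varpi_x(y,|y-z|)\,dy\,dz.
\end{gather*}
The double integral adds up the oscillations of $f$ over all scales around $x$. It is invariant under dilations, apart from the cut-offs at unit length. Let $\CD$ be the space with norm $\|f\|_\CD=\sup_{x\in\Omega}|f|_x$, and let $\CD_0$ be the closure in $\CD$ of the bounded Lipschitz functions. For functions of $(y,t)$ we use
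$$\|F\|_T=\sup_{x\in\Omega}\int_0^T|F(t)|_x\,dt.$$
A \emph{weak solution} of \eqref{Lin} is a function $v$ with zero trace such that $v$ and $\nabla v$ are integrable for the measure $\varpi_x(y,1)\,dy\,dt$ (for one, hence all, $x$), and such that the equation and the initial condition hold against test functions in $C_0^\infty(\Omega\times[0,T))$.

\begin{thm}\label{thm:lin}
Let $\Omega$ be semiconvex, let $0<T\le1$, and let $\rho_0$ be measurable with $0<\rho_1\le\rho_0\le\rho_2$. Let $m_0=g_0+\dv F_0$ with $g_0\in L_\infty(\Omega)$ and $F_0\in\CD$, and let $\|F\|_T<\infty$. Then \eqref{Lin} has a unique weak solution, and for every $x\in\Omega$
$$\int_0^T|\nabla v(t)|_x\,dt\le C\Bigl(T^{1/4}\|g_0\|_{L_\infty}+|F_0|_x+\int_0^T|F(t)|_x\,dt\Bigr).$$
The constant depends only on $N,s,r_0,\Lambda,\mu,\nu,\rho_1,\rho_2$.
\end{thm}

\subsection{Local well-posedness in semiconvex domains}
We pass to Lagrange coordinates. Let
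$$X(y,t)=y+\int_0^tv(y,\tau)\,d\tau,\qquad H=\int_0^t\nabla v\,d\tau,\qquad J=\det(I+H),$$
where $(\nabla v)_{ij}=\pd_jv_i$. The Eulerian unknowns are recovered from
\begin{equation}\label{Eul}
u(X(y,t),t)=v(y,t),\qquad\rho(X(y,t),t)=\rho_0(y)/J(y,t).
\end{equation}
Write $Lv=\dv(\BA\nabla v)$ with $\BA Z=\mu Z+(\mu+\nu)(\operatorname{tr}Z)I$. Then \eqref{NS} becomes
\begin{equation}\label{Lag}
\rho_0\pd_tv-Lv=\dv\bigl(\CN(H)\nabla v+\Pi(\rho_0,H)\bigr),\qquad v|_{\pd\Omega}=0,\qquad\rho_0v|_{t=0}=m_0,
\end{equation}
where
$$\CN(H)Z=\BA\bigl(Z(I+H)^{-1}\bigr)\cof(I+H)-\BA Z,\qquad\Pi(\rho_0,H)=-P(\rho_0/J)\cof(I+H).$$

\begin{thm}\label{thm:main}
Let $\Omega$ be semiconvex and $0<\rho_1<\rho_2$. There is $c_0>0$ such that the following holds. Let $\rho_0\in\CD$ with $\rho_1\le\rho_0\le\rho_2$, and let $m_0=g_0+\dv F_0$ with $g_0\in L_\infty(\Omega)$ and $F_0\in\CD_0$. Then for some $T>0$ problem \eqref{Lag} has a unique weak solution with $\|\nabla v\|_T\le c_0$. Moreover:
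\begin{enumerate}
\item The same $T$ serves in a neighbourhood of $(\rho_0,g_0,F_0)$ in $\CD\times L_\infty\times\CD$. There $\nabla v$ is a Lipschitz function of the data, for the norm $\|\cdot\|_T$.
\item $X(\cdot,t)$ is a bi-Lipschitz map of $\Omega$ onto itself, uniformly in $t$.
\item The pair \eqref{Eul} solves the two equations in \eqref{NS} in the sense of distributions, with $\rho_1/2\le\rho\le2\rho_2$ and $\|\nabla u(t)\|_{L_\infty}\le C/t$.
\end{enumerate}
\end{thm}

\begin{remark}
There is no smallness or compatibility condition. By Lemma \ref{lem:D}, for any $1\le q<\infty$ and a suitable $s$, the theorem admits all positive $\rho_0\in\text{const}+B^{N/q}_{q,1}(\Omega)$ bounded away from zero and all $m_0\in B^{N/q-1}_{q,1}(\Omega)$. For $N-1<q<2N$ the product $\rho_0u_0$ lies in the latter space when $u_0$ does, so the critical data of \cite{DT,KS} in this range are covered. We do not assert the Besov regularity of the solution which those papers obtain in smooth domains.
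\end{remark}

The remaining results are stated in Euler coordinates. For bounded $\Omega$, we call $(\rho,u)$ a \emph{solution with bounded density} on $(0,T)$ if $\rho>0$,
\begin{equation}\label{class}
\rho,\,1/\rho\in L_\infty(\Omega\times(0,T)),\qquad u\in L_\infty(0,T;L_2)\cap L_2(0,T;H^1_0),
\end{equation}
and \eqref{NS} holds against test functions in $C_0^\infty(\Omega\times[0,T))$.

\begin{cor}\label{cor:Eul}
Let $\Omega$ be bounded and semiconvex. Let $\rho_0\in\CD$ with $\inf\rho_0>0$, and let $m_0=\rho_0u_0$ with $u_0\in L_\infty(\Omega)$. Then for some $T>0$ problem \eqref{NS} has exactly one solution with bounded density such that $\nabla u\in L_1(0,T;L_\infty)$.
\end{cor}

Any positive H\"older continuous $\rho_0$ on $\overline\Omega$ is allowed here.

\subsection{Non-existence at a re-entrant corner}
For bounded $\Omega\subset\R^2$, let $\mathcal C$ be the Fr\'echet space of smooth vector fields on $\R^2$ with support in $\overline\Omega$. They vanish to infinite order on $\pd\Omega$. Together with a constant density, they therefore satisfy the compatibility conditions of all orders.

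\begin{thm}\label{thm:neg}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain which coincides, near one of its boundary points, with a sector of opening $\omega\in(\pi,2\pi)$. There is a dense $G_\delta$ set $\mathcal B\subset\mathcal C$ with the following property. If $\rho_0=\rho_*$ is a positive constant and $m_0=\rho_*u_0$ with $u_0\in\mathcal B$, then \eqref{NS} has no solution with bounded density on $(0,T)$, for any $T>0$.
\end{thm}

Thus every finite energy weak solution in the sense of Lions and Feireisl \cite{Lions,Fe} with such data satisfies $\operatorname{ess\,sup}\rho=\infty$ or $\operatorname{ess\,inf}\rho=0$ on $\Omega\times(0,T)$, for all $T>0$. The data may be arbitrarily small in any $C^k$ norm. Corollary \ref{cor:Eul} and Theorem \ref{thm:neg} give at once:

\begin{cor}
A simple polygon $\Omega$ is convex if and only if, for each constant $\rho_0>0$ and each $u_0\in\mathcal C$, problem \eqref{NS} has a solution with bounded density on some time interval.
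\end{cor}

The existence results are local in time, and Theorem \ref{thm:neg} is planar. Global existence for small data in convex domains is left open. Remark \ref{rem:frozen} shows that the global theorem of \cite{DT} cannot carry over unchanged.

\subsection{Short history}
Strong solutions in smooth domains were constructed by Tani \cite{Tani} and Solonnikov \cite{Sol}, and globally near equilibrium by Matsumura and Nishida \cite{MN}. Str\"ohmer \cite{St} combined Lagrange coordinates with semigroup theory. The critical theory in $\R^N$ is due to Danchin \cite{D00}, and the divergence form \eqref{Lag} is the one used in \cite{D14}. In domains, critical regularity was reached through $L_1$ maximal regularity in Besov spaces: by the Da Prato--Grisvard theory in \cite{DT}, and by resolvent estimates in \cite{KSh,KS}. Xu \cite{Xu} derived $L_1$ maximal regularity for the Lam\'e system with a rough density in the whole space from Gaussian bounds, and Section \ref{sec:semi} also goes through kernel bounds.

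For the incompressible Stokes system there is an extensive theory in rough domains; recent contributions are \cite{BG,Liang,MP}. For compressible flow, Kweon and Kellogg \cite{KK} and Kweon \cite{Kw} studied polygons, split the solution into a corner singularity and a regular part, and observed that the singularity is carried along streamlines. Error estimates for numerical schemes have been set on smooth domains approximated by polyhedra, because that is where strong solutions were available \cite{FHMN}. The preprint \cite{Ill} studies ill-posedness under the no-slip condition for an initial density which is discontinuous at a boundary point. In Theorem \ref{thm:neg} the data are smooth and the geometry alone is responsible. We know of no earlier well-posedness theorem for \eqref{NS} in arbitrary convex domains, and of no earlier non-existence theorem at corners.

On the elliptic side, Kozlov, Maz'ya and Schwab \cite{KMS} located the singular exponents of the Lam\'e system in three-dimensional cones. The proof of Lemma \ref{lem:cone} adapts their method. Polyhedra are treated in \cite{MR}, and the biharmonic equation in convex domains in \cite{MM}.

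\subsection{Why does convexity decide?}
Along a particle path $\log\rho$ changes by $-\int\dv u\,dt$, so the velocity gradient must be bounded in some sense. At a re-entrant corner $\dv u$ is unbounded on the wall, where the particles do not move. This is the source of Theorem \ref{thm:neg}.

In a convex domain a gradient bound alone would not be enough. Indeed $\nabla v$ re-enters \eqref{Lag} as a coefficient, and the map $F\mapsto\nabla v$ is a singular integral. We need the oscillations of $\nabla v$ to be summable over scales. If the boundary has slope $\beta_j$ and $\nabla v$ has size $a_j$ at the $j$-th scale, the boundary creates an oscillation of size $\beta_ja_j$. The series $\sum\beta_j$ may diverge. However, a convex wall also damps the gradient: roughly, $a_{j+1}\le(1-c\beta_j)a_j$, because the Poisson kernel of the Lam\'e system is a positive definite matrix. So $\sum\beta_ja_j$ converges. The scales that contribute depend on the boundary point, and this is why the supremum over $x$ is taken last in our norms.

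\section{Preparations}

\subsection{Symbols}
Dividing $\rho$ and $P$ by $\mu$, we assume from now on that
$$L=\Delta+\kappa\nabla\dv,\qquad\kappa>0,\qquad b:=\frac{\kappa}{\kappa+2}\in(0,1).$$
Then $\BA$ is symmetric and $\BA Z:Z\ge|Z|^2$. We write $\|\cdot\|_q$ for the $L_q$ norm in space. Functions with zero trace are extended by zero. The letters $C,c$ denote positive constants. Up to the end of Section \ref{sec:nl}, $\Omega$ is semiconvex. Put $\Omega_r(x)=\Omega\cap B_r(x)$ and
$$\|f\|_{x,r}=\Bigl(r^{-N}\int_{\Omega_r(x)}|f|^2\Bigr)^{1/2},\qquad\osc_{x,r}f=\inf_{M\ \text{constant}}\|f-M\|_{x,r}.$$
For $x\in\overline\Omega$ and $r\le8$ we have $|\Omega_r(x)|\ge cr^N$. Comparing successive means gives
\begin{equation}\label{tele}
\sup_{j\ge0}\|f\|_{x,2^{-j}r}\le C\Bigl(\|f\|_{x,r}+\sum_{j\ge0}\osc_{x,2^{-j}r}f\Bigr).
\end{equation}
For $0<r\le R\le1$ the weight satisfies
\begin{gather}
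(r/R)^N\varpi_x(y,r)\le\varpi_x(y,R)\le(r/R)^s\varpi_x(y,r),\label{W1}\\
\varpi_x(z,r)\le(1+|y-z|/r)^{N+1}\varpi_x(y,r),\qquad\int_{\R^N}\varpi_x(y,r)\,dy\le Cr^{-s}.\label{W2}
\end{gather}

\subsection{Products, composite functions and embeddings}
For a separable Banach space $Y$, define $\CD(Y)$ by using the norm of $Y$ in place of absolute values. By Tonelli's theorem, $\|\cdot\|_T$ is the norm of $\CD(L_1(0,T))$.

\begin{lem}\label{lem:D}
\begin{enumerate}
\item $\|f(x)\|_Y\le C|f|_x$ at each Lebesgue point of $f$. In particular $\CD(Y)\hookrightarrow L_\infty(\Omega,Y)$.
\item A bounded bilinear map $Y_1\times Y_2\to Y$ induces a bounded bilinear map $\CD(Y_1)\times\CD(Y_2)\to\CD(Y)$. If $\Phi$ is bounded and Lipschitz on the range of $f\in\CD(Y)$, then $\|\Phi(f)\|_\CD\le C_\Phi(1+\|f\|_\CD)$.
\item Bounded H\"older functions of exponent larger than $s$ belong to $\CD$. If $1\le q<N/s$, then $B^{N/q}_{q,1}(\Omega)\hookrightarrow\CD_0$ and $B^{N/q-1}_{q,1}(\Omega)\subset L_\infty+\dv\CD_0$.
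\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $f_r$ be the mean of $f$ over $\Omega_r(x)$. Then $\|f_{1/2}\|\le C|f|_x$, and
$$\|f_r-f_{r/2}\|\le Cr^{-2N}\iint_{\Omega_r(x)^2}\|f(y)-f(z)\|\,dy\,dz.$$
Summing over dyadic $r\le1/2$ produces the kernel $C(|y-x|+|y-z|)^{-2N}$ on $\Omega_{1/2}(x)^2$. It is at most $C|y-z|^{-N}\varpi_x(y,|y-z|)$.

(2) Use (1) and $f(y)g(y)-f(z)g(z)=(f(y)-f(z))g(y)+f(z)(g(y)-g(z))$. The statement on $\Phi$ is immediate.

(3) The first claim follows from \eqref{W2}. For the second we may assume $N<q<N/s$, by the Besov embeddings, and that $f$ is defined on $\R^N$. Since $\|\varpi_x(\cdot,r)\|_{q'}\le Cr^{-N/q}$,
$$|f|_x\le C\|f\|_q+C\int_{|h|<1}\|f(\cdot+h)-f\|_q\,|h|^{-N/q-N}dh\le C\|f\|_{B^{N/q}_{q,1}}.$$
Schwartz functions are dense in $B^{N/q}_{q,1}(\R^N)$, so $f\in\CD_0$. Finally, an element of $B^{N/q-1}_{q,1}(\R^N)$ has the form $g-\dv\nabla g$ with $g\in B^{N/q+1}_{q,1}(\R^N)$.
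\end{proof}

\section{$L_1$ integrability from local bounds}\label{sec:L1}

The two propositions of this section reduce Theorem \ref{thm:lin} to estimates on balls of radius $\sqrt t$. The local form of our seminorm is
$$\langle g\rangle_{x,R}=\iint_{\Omega_R(x)^2}\frac{|g(y)-g(z)|}{|y-z|^{N+s}(|y-z|+|y-x|)^{N-s}}\,dy\,dz.$$

\begin{prop}\label{prop:glue}
Let $0<r\le1$ and let $g$ be continuous in $\Omega$. Assume that for almost every $y_0\in\Omega$
$$|g(x')|+\langle g\rangle_{x',4r}\le\Theta(y_0)\qquad\text{for all }x'\in\Omega_{2r}(y_0).$$
Then $|g|_x\le C\int_\Omega\Theta(y_0)\varpi_x(y_0,r)\,dy_0$ for every $x\in\Omega$.
\end{prop}

\begin{proof}
Write $h=|y-z|$. By \eqref{W2}, $\varpi_x(y,h)$ and $\varpi_x(z,h)$ are comparable. Hence, by \eqref{W1}, the single integral in $|g|_x$ and the part $h\ge r$ of the double integral are at most $C\int|g|\varpi_x(\cdot,r)$, and $|g|\le\Theta$.

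The part $h<r$ is at most $Cr^{-N}\int_\Omega I(y_0)\,dy_0$, where $I(y_0)$ is the same integral restricted to $y\in\Omega_r(y_0)$. It suffices to show $I(y_0)\le Cr^N\varpi_x(y_0,r)\Theta(y_0)$. If $|x-y_0|<2r$, then $I(y_0)\le\langle g\rangle_{x,4r}$ and $r^N\varpi_x(y_0,r)\ge c$. If $|x-y_0|\ge2r$, then
$$\varpi_x(y,h)\le C(r/h)^s\varpi_x(y_0,r)\le Cr^N\varpi_x(y_0,r)\,h^{-s}(h+|y-y_0|)^{s-N},$$
and we use the hypothesis with $x'=y_0$.
\end{proof}

\begin{prop}\label{prop:int}
For $\delta>0$ let $\Theta_r(y)=r^{-N}\int_\Omega e^{-\delta|y-z|/r}|F(z)-F(y)|\,dz$. Then
$$\int_0^1\int_\Omega\Theta_r(y)\varpi_x(y,r)\,dy\,\frac{dr}r\le C_\delta|F|_x.$$
\end{prop}

\begin{proof}
By \eqref{W1}, the integral $\int_0^1r^{-N-1}e^{-\delta h/r}\varpi_x(y,r)\,dr$ is at most $Ch^{-N}\varpi_x(y,h)$ for $h<1$, and at most $Ce^{-\delta h/2}\varpi_x(y,1)$ for $h\ge1$. The region $|y-z|<1$ thus gives the double integral in $|F|_x$. By \eqref{W2}, the other region gives at most $C\int|F|\varpi_x(\cdot,1)$.
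\end{proof}

\section{On the Lam\'e equations near a convex boundary}\label{sec:ell}

We treat in turn cones, almost flat boundaries, convex domains and $\Omega$ itself.

Fix $\Lambda'>0$. Let $\CG$ be the family of sets $G=\{x_N>h(x')\}$ with $h:\R^{N-1}\to\R$ convex, $\Lambda'$-Lipschitz and $h(0)=0$. This family is invariant under dilations, and it is compact for locally uniform convergence of $h$. Put $G_r=G\cap B_r$. A \emph{solution in $G_r$} is a function $v\in H^1(B_r)$ which vanishes outside $G$ and satisfies $Lv=0$ in $G_r$. We write
$$a(r)=\Bigl(r^{-N}\int_{G_r}|\nabla v|^2\Bigr)^{1/2},\qquad o(r)=\inf_M\Bigl(r^{-N}\int_{G_r}|\nabla v-M|^2\Bigr)^{1/2}.$$

We shall use the following \emph{compactness property}. Let $G^n\to G$, and let $v_n$ be solutions in $G^n_1$ with $a(1)\le1$. Then a subsequence converges to a solution $v$ in $G_1$, weakly in $H^1(B_1)$ and strongly in $H^1(B_r)$ for $r<1$. Indeed, $v_n$ vanishes on a half-ball, so it is bounded in $H^1(B_1)$, and a weak limit is a solution. For a cut-off function $\chi$, both $v_n$ and $v$ satisfy
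$$\int\chi^2\BA\nabla v:\nabla v=-2\int\chi\,\BA\nabla v:(v\otimes\nabla\chi).$$
The right side passes to the limit by Rellich's theorem, which gives the strong convergence.

\subsection{The cone case}

\begin{lem}\label{lem:cone}
Let $\CK\in\CG$ be a cone which is not a half-space. There is $\theta\in(0,1)$ such that $a(\theta)\le a(1)/4$ for every solution in $\CK_1$.
\end{lem}

\begin{proof}
\emph{Step 1: reduction to homogeneous solutions.}
The complex solutions in $\CK_1$ form a Hilbert space with norm $a(1)$. On it, $T_tv=e^tv(e^{-t}\cdot)$ is a strongly continuous semigroup, compact for $t>0$, and $\|T_tv\|=a(e^{-t})$. It suffices to show that $T_1$ has spectral radius less than $1$. If not, $T_1$ has an eigenvalue of modulus at least $1$. Its eigenspace is finite-dimensional and invariant under the semigroup, so it contains a common eigenvector. We obtain a non-zero solution
$$v=|x|^zU(\hat x),\qquad\hat x=x/|x|,\qquad U\in H^1_0(\Sigma),\qquad\Sigma=\CK\cap\mathbb S^{N-1},$$
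with $z=\sigma+i\tau$ and $\sigma\le1$. Since $\nabla v\in L_2(\CK_1)$, we have $m:=2\sigma+N-2>0$.

\emph{Step 2: two identities.}
After a rotation, $\Sigma$ lies in the hemisphere $\Sigma_+=\{x_N>0\}$. Norms and derivatives are now taken on the sphere. Let $f=\hat x\cdot U$ and $\dv v=|x|^{z-1}d$, so that
\begin{equation}\label{d}
d=(z+N-1)f+\dv_\Sigma(U-f\hat x).
\end{equation}
Put $q=\int d\bar f$. The equation $Lv=0$ reads
$$\Delta_\Sigma U+z(z+N-2)U+\kappa\bigl((z-1)d\,\hat x+\nabla_\Sigma d\bigr)=0.$$
It also implies $\Delta(x\cdot v)=(2+\kappa(1-z))\dv v$, where $x\cdot v=|x|^{z+1}f$. We test the first equation with $\bar U$, using \eqref{d}, and the second with $\bar f$:
\begin{align}
\|\nabla U\|^2-z(z+N-2)\|U\|^2+\kappa\|d\|^2-\kappa mq&=0,\label{I}\\
\|\nabla f\|^2-(z+1)(z+N-1)\|f\|^2+(2+\kappa(1-z))q&=0.\label{II}
\end{align}
The first Dirichlet eigenvalue of $\Sigma_+$ is $N-1$, and $\Sigma$ omits an open part of $\Sigma_+$. Hence $\|\nabla U\|^2>(N-1)\|U\|^2\ge\sigma(\sigma+N-2)\|U\|^2$, and \eqref{I} gives
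$$\re q>\|d\|^2/m,\qquad\kappa\im q=-\tau\|U\|^2.$$
The imaginary part of \eqref{II} is then
$$\tau\bigl[(2\sigma+N)\|f\|^2+(2/\kappa+1-\sigma)\|U\|^2+\kappa\re q\bigr]=0,$$
so $\tau=0$. With $\gamma=(\sigma+1)(\sigma+N-1)$, the real part gives
\begin{equation}\label{III}
\|\nabla f\|^2+\frac2m\|d\|^2<\gamma\|f\|^2.
\end{equation}
In particular $0<\gamma\le2N$.

\emph{Step 3: contradiction.}
Let $f_*$ be the mean of $f$ over $\Sigma_+$. We claim that $\|\nabla f\|^2\ge2N\|f-f_*\|_{L_2(\Sigma_+)}^2$. Write $f=f_0+f_1$, where $f_0$ is the average of $f$ over the orthogonal maps fixing $e_N$. This splitting is orthogonal in $L_2$ and in $H^1_0$. The even extension of $f_0-f_*$ to the sphere and the odd extension of $f_1$ are both orthogonal to the spherical harmonics of degrees $0$ and $1$. The next eigenvalue is $2N$, which proves the claim.

By \eqref{d}, $\|d\|^2\ge(\sigma+N-1)^2|\Sigma_+||f_*|^2$. Also $\frac2m(\sigma+N-1)^2\ge\gamma$, because
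$$2(\sigma+N-1)-(\sigma+1)m=(1-\sigma)(N+2\sigma)\ge0.$$
So the left side of \eqref{III} is at least $\gamma(\|f-f_*\|^2+|\Sigma_+||f_*|^2)=\gamma\|f\|^2$, a contradiction.
\end{proof}

\subsection{The almost flat case}
We call $G\in\CG$ \emph{$\ve$-flat at scale $r$} if, for some $\xi\in\R^{N-1}$, we have $0\le h(x')-\xi\cdot x'\le\ve r$ whenever $|x'|\le r$.

\begin{lem}\label{lem:flat}
There is $\ve>0$ such that, if $G$ is $\ve$-flat at scale $r$, every solution in $G_r$ satisfies $\sum_{j\ge0}o(2^{-j}r)\le Ca(r)$.
\end{lem}

\begin{proof}
Dilate so that $r=4$, and rotate the supporting plane to $\{x_N=0\}$. Then $G\subset\R^N_+$ and $G_2=\{x_N>\phi(x')\}\cap B_2$, where $\phi$ is convex, $\phi(0)=0$ and $0\le\phi\le4\ve$ for $|x'|\le2$. Let $\theta\le1/16$ be fixed in Step 1, and put
$$r_j=\theta^j,\qquad a_j=a(r_j),\qquad\beta_j=\sup_{|x'|\le r_j}|\nabla\phi|\le4\ve,$$
$$E_j=\min_{A\in\R^N}\Bigl(r_j^{-N}\int_{G_{r_j}}|\nabla v-A\otimes e_N|^2\Bigr)^{1/2},\qquad\eta_j=E_j+\beta_ja_j.$$
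Let $A_j$ be the minimizer, so $|A_j|\le Ca_j$. It suffices to prove $\sum\eta_j\le Ca_0$.

\emph{Step 1: the excess.} We show that
\begin{equation}\label{excess}
E_{j+1}\le\tfrac12E_j+C\beta_ja_j.
\end{equation}
By scaling take $r_j=1$. In the half-ball $B_{1/2}^+$, the function $\tilde v(y)=v(y',y_N+\phi(y'))$ satisfies $L\tilde v=\dv F$ with $|F|\le C\beta_j|\nabla\tilde v|$. Let $w$ solve $Lw=0$ in $B^+_{1/2}$ with the boundary values of $\tilde v$. Then $\|\nabla(\tilde v-w)\|_2\le C\beta_ja_j$. The solution $w-A_jy_N$ vanishes on the flat boundary, so $|\nabla^2w|\le C\eta_j$ in $B_{1/4}^+$. Moreover $\nabla w(0)$ has the form $A\otimes e_N$. Thus $E_{j+1}\le C\theta\eta_j+C\theta^{-N/2}\beta_ja_j$, and we fix $\theta$ with $C\theta\le1/2$.

\emph{Step 2: the amplitude.} The Poisson kernel of $L$ in $\R^N_+$ is
$$\Psi(x)=\frac2{|\mathbb S^{N-1}|}\,\frac{x_N}{|x|^N}\bigl[(1-b)I+Nb\,\hat x\otimes\hat x\bigr].$$
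We need two of its properties. First, $\int\Psi(x',t)\,dx'=I$ for $t>0$, because $\hat x\otimes\hat x$ has mean $I/N$ on a hemisphere. Second, $L(\Psi e)=0$ off the origin for each unit vector $e$. To check this, let $k=x_N|x|^{-N}$. Up to a constant factor, $\Psi e=(1-b)ke+b\,x\bigl((e\cdot e_N)|x|^{-N}-\pd_ek\bigr)$. Its Laplacian is $-2b\nabla\pd_ek$, its divergence is $(1-b)\pd_ek$, and $2b=\kappa(1-b)$.

Let $\zeta$ be smooth, radial and non-decreasing, with $\zeta=0$ on $B_{1/2}$ and $\zeta=1$ outside $B_{3/4}$. Put $\zeta_j=\zeta(\cdot/r_j)$, and define $p_j\in\R^N$ by
$$e\cdot p_j=-\int_{\R^N_+}v\cdot L(\zeta_j\Psi e)\,dx.$$
The kernel $L(\zeta_j\Psi e)$ is supported in $B_{r_j}\setminus B_{r_j/2}$ and is bounded by $Cr_j^{-N-1}$. Let $\BB A=A+\kappa A_Ne_N$, the last column of $\BA(A\otimes e_N)$. For $t>0$, integration by parts gives
\begin{align*}
-\int_{x_N>t}(x_N-t)A\cdot L(\zeta_j\Psi e)
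&=\int_{x_N>t}(x_N-t)A\cdot L((1-\zeta_j)\Psi e)\\
&=\int_{x_N=t}\BB A\cdot(1-\zeta_j)\Psi e.
\end{align*}
Letting $t\to0$, we see that the function $Ax_N$ has amplitude $\BB A$. Poincar\'e's inequality for $v-A_j(x_N-\phi)_+$ and the bound $\phi\le\beta_jr_j$ give $\|v-A_jx_N\|_{L_2(B^+_{r_j})}\le Cr_j^{1+N/2}\eta_j$. Hence, for small $\ve$,
\begin{equation}\label{amp}
|p_j-\BB A_j|\le C\eta_j,\qquad a_j\le C(|p_j|+E_j).
\end{equation}

\emph{Step 3: the amplitude is damped.}
Let $\chi_j=\zeta_{j+1}-\zeta_j\ge0$, $\psi=\chi_j\Psi e$ and $\tilde\psi(x)=\psi(x',x_N-\phi(x'))$. Since $\psi=0$ on $\{x_N=0\}$, we have $\tilde\psi\in H_0^1(G_{r_j})$. Also $|\nabla(\psi-\tilde\psi)|\le C\beta_jr_j^{-N}$. Both $\BA\nabla v$ and constant matrices are orthogonal to $\nabla\tilde\psi$ on $G$. Therefore
\begin{align*}
e\cdot(p_{j+1}-p_j)&=\int_G\BA\nabla v:\nabla\psi\\
&=\BA(A_j\otimes e_N):\int_G\nabla\psi+\int_G\BA(\nabla v-A_j\otimes e_N):\nabla(\psi-\tilde\psi).
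\end{align*}
The last term is $O(\beta_jE_j)$. For $i<N$ we have $\int_G\pd_i\psi=\int\psi(x',\phi)\pd_i\phi\,dx'=O(\beta_j^2)$, while
$$\int_G\pd_N\psi=-\int\psi(x',\phi)\,dx'=-M_je+O(\beta_j^2),\qquad M_j:=\int\phi(x')\,(\chi_j\pd_N\Psi)(x',0)\,dx'.$$
Since $|M_j|\le C\beta_j$, \eqref{amp} gives
\begin{equation}\label{rec}
p_{j+1}=(I-M_j)p_j+O(\beta_j\eta_j).
\end{equation}
The matrix $\pd_N\Psi(x',0)$ is symmetric and at least $c|x'|^{-N}I$, because $0<b<1$. If $\xi$ is a gradient of $\phi$ at a point with $|x'|\le r_{j+1}$, then convexity and $\phi\ge0$ give $\phi(x')\ge\xi\cdot x'-|\xi|r_{j+1}$. So $\phi\ge|\xi|r_{j+1}$ on a fixed fraction of the annulus $2r_{j+1}<|x'|<4r_{j+1}$, where $\chi_j=1$. It follows that $M_j\ge c\beta_{j+1}I$. For small $\ve$, \eqref{rec} now yields
\begin{equation}\label{damp}
(1+c\beta_{j+1})|p_{j+1}|\le|p_j|+C\beta_j\eta_j.
\end{equation}

\emph{Step 4: summation.}
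All sums run over $0\le j\le n$. By \eqref{damp}, $\sum\beta_j|p_j|\le Ca_0+C\ve\sum\eta_j$. By \eqref{amp} the same bound holds for $\sum\beta_ja_j$, and by \eqref{excess} for $\sum E_j$. So $\sum\eta_j\le Ca_0+C\ve\sum\eta_j$. We fix $\ve$ with $C\ve\le1/2$ and let $n\to\infty$.
\end{proof}

\subsection{The convex case}

\begin{prop}\label{prop:convex}
There is $C=C(N,\kappa,\Lambda')$ such that $\sum_{j\ge0}o(2^{-j})\le Ca(1)$ for each $G\in\CG$ and each solution in $G_1$.
\end{prop}

\begin{proof}
Let $\ve$ be as in Lemma \ref{lem:flat}. We claim that there is $\theta_0>0$ such that, for each $G$ and $v$, some $r\in[\theta_0,1/2]$ satisfies
\begin{equation}\label{alt}
G\text{ is }\ve\text{-flat at scale }r,\qquad\text{or}\qquad a(r)\le a(1)/2.
\end{equation}
Otherwise there are $G^n$ and $v_n$ with $a(1)=1$ for which \eqref{alt} fails on $[1/n,1/2]$. Let $G,v$ be a limit, and let $\CK=\lim_{r\to0}G/r$ be the tangent cone of $G$.

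Suppose that $\CK$ is a half-space. Then $h$ is differentiable at $0$, and $G$ is $\ve/2$-flat at a small scale $r$ with $\xi=\nabla h(0)$. Subgradients of $h_n$ at $0$ converge to $\xi$. So $G^n$ is $\ve$-flat at scale $r$ for large $n$, a contradiction.

Suppose that $\CK$ is not a half-space. Lemma \ref{lem:cone} and the compactness property, applied to $G/r\to\CK$, give $a(\theta r)\le a(r)/2$ for $v$ and all small $r$. Thus $a(r)<1/2$ for some $r\le1/2$. By strong convergence the same holds for $v_n$ with large $n$. This proves the claim.

Now apply \eqref{alt} repeatedly, rescaling each time. As long as the second alternative holds, we obtain radii $R_k$ with $\theta_0\le R_{k+1}/R_k\le1/2$ and $a(R_k)\le2^{-k}a(1)$. The dyadic scales between $R_{k+1}$ and $R_k$ contribute at most $C2^{-k}a(1)$. If the first alternative ever occurs, Lemma \ref{lem:flat} bounds the rest of the sum.
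\end{proof}

\subsection{The semiconvex case}

\begin{prop}\label{prop:Omega}
Let $x\in\Omega$, $0<r\le8$ and $r_j=2^{-j}r$. Let $v\in H^1(B_r(x))$ vanish outside $\Omega$, and let $Lv=f\in L_2(\Omega_r(x))$. Then for all $n\ge0$
$$S_n(v):=\max_{j\le n}\|\nabla v\|_{x,r_j}+\sum_{j\le n}\osc_{x,r_j}\nabla v\le C\Bigl(\|\nabla v\|_{x,r}+\sum_{j\le n}r_j\|f\|_{x,r_j}\Bigr).$$
\end{prop}

\begin{proof}
\emph{Step 1: superposition.} Suppose that, for some domain and some centre $x$, the estimate holds for $f=0$ and all radii up to $r$. We show that $Lv=f+\dv F$ then implies
\begin{equation}\label{super}
S_n(v)\le C\Bigl(\|\nabla v\|_{x,r}+\sum_{j\le n}\epsilon_j\Bigr),\qquad\epsilon_j=r_j\|f\|_{x,r_j}+\|F\|_{x,r_j}.
\end{equation}
Let $w_j\in H^1_0(\Omega_{r_j}(x))$ solve $Lw_j=Lv$, so that $\|\nabla w_j\|_{x,r_j}\le C\epsilon_j$. On $B_{r_k}(x)$ write
$$v=(v-w_0)+\sum_{j=1}^k(w_{j-1}-w_j)+w_k.$$
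The function $w_{j-1}-w_j$ solves the homogeneous equation in $\Omega_{r_j}(x)$. Its total contribution to the scales $k\ge j$ is therefore at most $C(\epsilon_{j-1}+\epsilon_j)$. The first term is treated in the same way, and the last contributes $C\epsilon_k$ at scale $k$. This proves \eqref{super}. It remains to treat $f=0$.

\emph{Step 2: centre on the boundary.} Take the centre $0\in\pd\Omega$ and the coordinates of Definition \ref{dom}. Near $0$, the map $y=(x',x_N+\Lambda|x'|^2)$ takes $\Omega$ to a set $G\in\CG$, with $\Lambda'$ depending on $\Lambda$ and $r_0$. (Extend $h+\Lambda|x'|^2$ from a smaller ball as the supremum of its supporting affine functions.) The transformed function satisfies $L\tilde v=\dv F$ with $|F|\le C|y||\nabla\tilde v|$. By Proposition \ref{prop:convex} and \eqref{tele}, Step 1 applies in $G$. It gives $S_n(\tilde v)\le C\|\nabla\tilde v\|_{0,r}+CrS_n(\tilde v)$, and the last term is absorbed when $r$ is small. We return to $v$ by $\nabla v=\nabla\tilde v\,(I+O(|y|))$. Larger $r$ adds only a bounded number of scales.

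\emph{Step 3: centre in $\Omega$.} Let $x_0\in\pd\Omega$ be nearest to $x$, and $d=|x-x_0|$. For $d\le r_j\le r/8$ we have $B_{r_j}(x)\subset B_{2r_j}(x_0)\subset B_{r/2}(x_0)\subset B_r(x)$, and Step 2 applies. With $d'=\min(d,r)$, it also gives $\|\nabla v\|_{x,d'}\le C\|\nabla v\|_{x,r}$. For $r_j<d'$, interior regularity gives $\osc_{x,r_j}\nabla v\le C(r_j/d')\|\nabla v\|_{x,d'}$. We sum and use \eqref{tele}.
\end{proof}

\begin{cor}\label{cor:local}
Let $x\in\Omega$ and $R\le4$. If $v\in H^1(B_{2R}(x))$ vanishes outside $\Omega$ and $Lv=f\in L_\infty(\Omega_{2R}(x))$, then
$$\langle\nabla v\rangle_{x,R}\le C\bigl(\|\nabla v\|_{x,2R}+R\|f\|_\infty\bigr).$$
\end{cor}

\begin{proof}
Split the integral according to the dyadic size $r$ of $\max(|y-x|,|z-x|)$. By Proposition \ref{prop:Omega}, it suffices to show for $r\le R$ that
\begin{equation}\label{Ws1}
r^{s-N}\iint_{\Omega_r(x)^2}\frac{|\nabla v(y)-\nabla v(z)|}{|y-z|^{N+s}}\,dy\,dz\le C\bigl(\osc_{x,2r}\nabla v+r\|f\|_\infty\bigr).
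\end{equation}
Scale to $r=1$. Let $g=\nabla v-M$ on $\Omega_2(x)$, with $M$ the optimal constant, and $g=0$ elsewhere. Let $g^*$ be its maximal function and $d(y)=\min(1,\dist(y,\pd\Omega))$. For $|y-z|<d(y)/4$, interior regularity gives
$$|g(y)-g(z)|\le C\bigl(|y-z|/d(y)\bigr)^{1/2}\bigl(g^*(y)+\|f\|_\infty\bigr).$$
For $|y-z|\ge d(y)/4$ we also have $|y-z|\ge d(z)/5$, and we bound the difference by $|g(y)|+|g(z)|$. So the integral is at most $C\int_{\Omega_1(x)}d^{-s}(g^*+\|f\|_\infty)$. As $s<1/2$ and the boundary is Lipschitz, $d^{-s}$ is bounded in $L_2(\Omega_1(x))$. The maximal inequality gives \eqref{Ws1}.
\end{proof}

\section{On the Lam\'e semigroup in $\Omega$, a proof of Theorem \ref{thm:lin}}\label{sec:semi}

\subsection{Resolvent and kernel estimates}
To obtain the dependence on the density, we allow a complex measurable coefficient $\varrho$ with $|\arg\varrho|\le\pi/8$ and with $|\varrho|$ bounded above and below. For $|\arg\lambda|\le5\pi/8$, the form
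$$e^{-i(\arg\lambda)/2}\int_\Omega\bigl(\lambda\varrho\,v\cdot\bar\varphi+\BA\nabla v:\nabla\bar\varphi\bigr)$$
has real part at least $c(|\lambda|\|v\|_2^2+\|\nabla v\|_2^2)$ at $\varphi=v\in H^1_0$. So $R(\lambda)=(\lambda\varrho-L)^{-1}$ exists for $\lambda\neq0$. Let
$$K(t)=\frac1{2\pi i}\int e^{\lambda t}R(\lambda)\,d\lambda,$$
the integral being over the boundary of $\{|\arg\lambda|\le5\pi/8,\ |\lambda|\ge1/t\}$. Then $K(t)\varrho$ is the analytic semigroup on $L_2$ generated by $\varrho^{-1}L$. In particular $\varrho\pd_tK=LK$ and $K(t+t')=K(t)\varrho K(t')$. The operator $K(t)$ is symmetric for the bilinear pairing $\int f\cdot g$.

\begin{prop}\label{prop:kernel}
There is $\delta>0$ with the following property. Let $0<t\le1$, $r=\sqrt t$, and $v=K(t)(g+\dv F)$ with $g,F\in C_0^\infty(\Omega)$. Then for $y\in\Omega$
\begin{equation}\label{kernel}
\bigl(|v|+r|\nabla v|+r^2|\pd_tv|\bigr)(y)\le Cr^{-N}\int_\Omega e^{-\delta|y-z|/r}\bigl(|g|+r^{-1}|F|\bigr)(z)\,dz.
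\end{equation}
\end{prop}

\begin{proof}
We use Davies' exponential weights \cite{Dav}. Let $W=e^\varphi$, where $\varphi$ is bounded and $|\nabla\varphi|\le\delta/r$. Test the resolvent equation with $W^2\overline{R(\lambda)g}$. For small $\delta$ and $|\lambda|\ge1/t$, this gives
$$|\lambda|\,\|WR(\lambda)g\|_2+|\lambda|^{1/2}\|W\nabla R(\lambda)g\|_2\le C\|Wg\|_2.$$
Let $v_k=t^k\pd_t^kK(t)g$, so that $Lv_k=r^{-2}\varrho v_{k+1}$. Fix $x\in\Omega$ and put $\Theta=r^{-N/2}\|Wg\|_2/W(x)$. The contour integral gives $\|v_k\|_{x,r}+r\|\nabla v_k\|_{x,r}\le C_k\Theta$.

Suppose that $\|v_k\|_{x,r_j}\le C_k2^{j\gamma}\Theta$ for all $j,k$, where $r_j=2^{-j}r$. This holds with $\gamma=N/2$. Proposition \ref{prop:Omega} gives $r\|\nabla v_k\|_{x,r_j}\le C_k2^{j\gamma'}\Theta$ with $\gamma'=\max(\gamma-1/2,0)$. By Poincar\'e's inequality on balls,
$$\|v_k\|_{x,r_n}\le C\Bigl(\|v_k\|_{x,r}+\sum_{j\le n}r_j\|\nabla v_k\|_{x,r_j}\Bigr)\le C_k2^{n\gamma'}\Theta.$$
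After $N$ steps the exponent is $0$. Hence
\begin{equation}\label{2inf}
\|Wv_k\|_\infty+r\|W\nabla v_k\|_\infty\le C_kr^{-N/2}\|Wg\|_2.
\end{equation}
The weight $1/W$ is also admissible, so by duality
$$\|WK(t)(g+\dv F)\|_2\le Cr^{-N/2}\bigl\|W(|g|+r^{-1}|F|)\bigr\|_1.$$
We compose the two bounds by means of $K(t)=K(t/2)\varrho K(t/2)$. Then we take $\varphi=-\delta\min(|\cdot-y|,R)/r$ and let $R\to\infty$. The functions $\pd_t^kv$ are $C^1$ inside $\Omega$ by interior regularity, so the estimate holds at every $y$.
\end{proof}

By \eqref{kernel} and density, $K(t)(g+\dv F)$ is defined for all $g,F\in L_1(\Omega,\varpi_x(\cdot,1))$. It still satisfies \eqref{kernel} and $Lv=\varrho\pd_tv$, and it vanishes on $\pd\Omega$. For a constant matrix $M$ we have $K(t)\dv M=0$. Indeed, if $\chi_R$ is a cut-off to a large ball, then $K(t)\dv(\chi_RM)=K(t)(M\nabla\chi_R)\to0$.

\subsection{A proof of Theorem \ref{thm:lin}}
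Let $v=K(t)\dv F$ and $r=\sqrt t$. We may replace $F$ by $F-F(y_0)$ in \eqref{kernel}. With $\Theta_r$ as in Proposition \ref{prop:int}, this gives
$$|\nabla v|+r|Lv|\le Cr^{-2}\Theta_r(y_0)\qquad\text{on }\Omega_{10r}(y_0).$$
By Corollary \ref{cor:local}, $\nabla v$ satisfies the hypothesis of Proposition \ref{prop:glue} with $\Theta=Ct^{-1}\Theta_r$. Proposition \ref{prop:int} then gives the main estimate
\begin{equation}\label{L1}
\int_0^1|\nabla K(t)\dv F|_x\,dt\le C|F|_x.
\end{equation}
For bounded $g$ we take instead $\Theta=C\|g\|_\infty/r$ and use \eqref{W2}:
\begin{equation}\label{Linf}
|\nabla K(t)g|_x\le Ct^{-(1+s)/2}\|g\|_\infty.
\end{equation}

Now let $\varrho=\rho_0$ and define
\begin{equation}\label{Duh}
v(t)=K(t)m_0+\int_0^tK(t-\tau)\dv F(\tau)\,d\tau.
\end{equation}
The estimate of the theorem follows from \eqref{L1}, \eqref{Linf} and Fubini's theorem. The integrability of $v$ follows from \eqref{kernel}. For $m=g+\dv F$ and $\psi\in C_0^\infty(\Omega)$ we have
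$$\int\rho_0K(t)m\cdot\psi=\langle m,\psi\rangle+\int_0^t\!\!\int K(\tau)m\cdot L\psi\,d\tau.$$
This holds for $g,F\in C_0^\infty(\Omega)$ by semigroup theory, and in general by \eqref{kernel}. Hence \eqref{Duh} is a weak solution.

For uniqueness, let $v$ be a weak solution with zero data. Given $\varphi\in C_0^\infty(\Omega\times(0,T))$, put $\psi(t)=\int_t^TK(\tau-t)\varphi(\tau)\,d\tau$. Then $-\rho_0\pd_t\psi-L\psi=\varphi$, and $\psi$ vanishes on $\pd\Omega$ and near $t=T$. By \eqref{kernel}, applied to $\varphi$ and $\pd_t\varphi$, the functions $\psi$, $\pd_t\psi$, $\nabla\psi$ and $L\psi$ are $O(e^{-\delta|y|})$. So $\psi$ is an admissible test function, by dominated convergence. We obtain $\iint v\cdot\varphi=0$, and $v=0$. \qed

\medskip
We record two supplements. For $\vartheta\in\{0,1/4\}$ let $\|\cdot\|_{T,\vartheta}$ be the norm of $\CD(Y_1)$, where $Y_1=L_1((0,T),t^{-\vartheta}dt)$. Since $t^{-\vartheta}\le\tau^{-\vartheta}$ for $\tau<t$, the same proof gives
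\begin{equation}\label{weighted}
\|\nabla v\|_{T,\vartheta}\le C\bigl(T^{(1-s)/2-\vartheta}\|g_0\|_\infty+\|F_0\|_\CD+\|F\|_{T,\vartheta}\bigr),
\end{equation}
provided that $F_0=0$ when $\vartheta=1/4$. The power of $T$ is positive.

Next let $v'$ be the solution with the same $m_0,F$ and another real density $\rho_0'$. Formula \eqref{Duh} with $\varrho=\rho_0+\zeta(\rho_0'-\rho_0)$ is holomorphic in $\zeta$ and obeys \eqref{weighted} for $|\zeta|\le c/\|\rho_0'-\rho_0\|_\infty$. By Cauchy's formula,
\begin{equation}\label{Liprho}
\|\nabla v-\nabla v'\|_{T,\vartheta}\le C\|\rho_0-\rho_0'\|_\infty\times\bigl(\text{right side of \eqref{weighted}}\bigr).
\end{equation}

\section{On the nonlinear problem, proofs of Theorem \ref{thm:main} and Corollary \ref{cor:Eul}}\label{sec:nl}

\subsection{A proof of Theorem \ref{thm:main}}
We take $\vartheta=0$. If $m_0$ is bounded, the argument also works with $\vartheta=1/4$, so we keep $\vartheta$ in the notation.

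\emph{Step 1: the fixed point.}
For $Z\in\CD(Y_1)$ put $H=\int_0^tZ\,d\tau$, and let $Y_\infty=C[0,T]$. Then $\|H\|_{\CD(Y_\infty)}\le\|Z\|_{T,\vartheta}$. Let $\|Z\|_{T,\vartheta}\le c_0$. By Lemma \ref{lem:D}, for small $c_0$ we have
\begin{equation}\label{small}
|H|\le1/2,\qquad1/2\le J\le2,\qquad|\CN(H)|\le1/4.
\end{equation}
We have $\CN(0)=0$ and $\CN(H)-\CN(H')=\int_0^1D\CN(H'+\tau(H-H'))\,d\tau\,(H-H')$, and there is a similar formula for $\Pi$. Lemma \ref{lem:D}, applied to the products $Y_\infty\times Y_\infty\to Y_\infty$ and $Y_\infty\times Y_1\to Y_1$, gives in this ball
\begin{align*}
\|\CN(H)Z-\CN(H')Z'\|_{T,\vartheta}&\le Cc_0\|Z-Z'\|_{T,\vartheta},\\
\|\Pi(\rho_0,H)\|_{T,\vartheta}&\le C_*T^{3/4},\\
\|\Pi(\rho_0,H)-\Pi(\rho_0',H')\|_{T,\vartheta}&\le C_*T^{3/4}\bigl(\|Z-Z'\|_{T,\vartheta}+\|\rho_0-\rho_0'\|_\CD\bigr).
\end{align*}
Only $C_*$ depends on $P$ and on the $\CD$ norms of the densities.

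Let $\Gamma Z=\nabla v$, where $v$ solves \eqref{Lin} with $F=\CN(H)Z+\Pi(\rho_0,H)$. We use \eqref{weighted} with the constant belonging to densities in $[\rho_1/2,4\rho_2]$. First fix $c_0$ so that the $\CN$ part of $\Gamma$ is $1/4$-Lipschitz. Since $F_0\in\CD_0$, we can move the divergence of a Lipschitz approximation of $F_0$ into $g_0$. So we may assume that $F_0$ contributes at most $c_0/4$. Then choose $T$ so that $g_0$ and $\Pi$ together contribute at most $c_0/4$ and the $\Pi$ part is $1/4$-Lipschitz. Now $\Gamma$ is a $1/2$-contraction from the ball of radius $c_0$ into the ball of radius $3c_0/4$. This gives existence and uniqueness. Together with \eqref{Liprho}, it gives (1).

\emph{Step 2: the flow.}
The zero extension of $\int_0^tv\,d\tau$ is $1/2$-Lipschitz on $\R^N$, by \eqref{small}. So $X(\cdot,t)$ is a bi-Lipschitz map of $\R^N$ onto itself which fixes every point outside $\Omega$. This proves (2).

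\emph{Step 3: bounds at fixed times.}
We use Angenent's parameter trick \cite{An}. For $1/2\le\sigma\le1$, the function $v_\sigma(t)=\sigma v(\sigma t)$ solves \eqref{Lag} with the same $m_0$, with $\rho_0/\sigma$ as the coefficient in the linear problem, and with $\sigma\Pi$ in place of $\Pi$. Its gradient lies in our ball. By \eqref{Liprho}, $\|\nabla v_\sigma-\Gamma\nabla v_\sigma\|_{T,\vartheta}\le C(1-\sigma)$, and hence $\|\nabla v_\sigma-\nabla v\|_{T,\vartheta}\le C(1-\sigma)$.

So the function $n_x(\tau)=e^{(1-\vartheta)\tau}|\nabla v(e^\tau)|_x$ on $(-\infty,\log T)$ satisfies $\|n_x\|_{L_1}\le c_0$ and $\|n_x(\cdot-h)-n_x\|_{L_1}\le Ch$ for small $h>0$. It is therefore of bounded variation and essentially bounded, uniformly in $x$. By Lemma \ref{lem:D}(1) and Fubini's theorem,
\begin{equation}\label{ptw}
\|\nabla v(t)\|_\infty\le Ct^{\vartheta-1}\qquad\text{for almost every }t.
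\end{equation}

\emph{Step 4: Euler coordinates.}
By \eqref{ptw} and the boundary condition, $v$ is locally bounded for $t>0$. For $\varphi\in C_0^\infty(\Omega\times(0,T))$, the function $\psi(y,t)=\varphi(X(y,t),t)$ is thus Lipschitz with compact support. It satisfies
$$\pd_t\psi=(\pd_t\varphi+u\cdot\nabla\varphi)\circ X,\qquad\nabla\psi=(\nabla\varphi\circ X)(I+H).$$
We insert $\psi$ into \eqref{Lag} and into $\pd_t\rho_0=0$, and change variables. This gives the two equations in \eqref{NS}. The bounds in (3) follow from \eqref{small} and \eqref{ptw}. \qed

\subsection{A proof of Corollary \ref{cor:Eul}}
Construct $v$ with $\vartheta=1/4$, so that $\|\nabla v(t)\|_\infty\le Ct^{-3/4}$. Freeze $H$, put $v^0=0$, and let $v^{n+1}$ solve \eqref{Lin} with $F=\CN(H)\nabla v^n+\Pi(\rho_0,H)$. This iteration converges to $v$ in $\|\nabla\cdot\|_T$. By \eqref{small} and the energy estimate, it also converges in $L_\infty(L_2)\cap L_2(H_0^1)$. So $v$ and $u$ belong to this space. The change of variables of Step 4 is now valid for test functions up to $t=0$, and existence follows.

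Let $(\rho',u')$ be another solution in the stated class. Since $\nabla u'\in L_1(L_\infty)$, it has a bi-Lipschitz flow $X'$, and $\rho'\circ X'=\rho_0/J'$. The function $v'=u'\circ X'$ solves \eqref{Lag} in the energy class. Suppose that $v=v'$ up to a time $t_0\in[0,T)$, and let $D$ be the $L_2$ norm of $\nabla(v-v')$ on $\Omega\times(t_0,t_0+\tau)$. For small $\tau$ we have $|\CN(H')|\le1/2$ there, and $\|(H-H')(t)\|_2\le(t-t_0)^{1/2}D$. The energy estimate for $v-v'$ gives
$$D\le\frac12D+C\Bigl(\int_{t_0}^{t_0+\tau}(t-t_0)\,t^{-3/2}\,dt\Bigr)^{1/2}D\le\Bigl(\frac12+C\tau^{1/4}\Bigr)D.$$
So $D=0$ for small $\tau$, and $v=v'$ on $(0,T)$. \qed

\begin{remark}\label{rem:frozen}
Let $\Omega$ be convex, and let $x_0\in\pd\Omega$ be a point whose tangent cone $\CK$ is not a half-space. By Fatou's lemma, $|H(t)|_{x_0}<\infty$. The proof of Lemma \ref{lem:D}(1) shows that $H(t)$ has a limit $M$ in the mean at $x_0$. The blow-ups of $X-y$ at $x_0$ converge on $\CK$ to the linear map $M$, which must vanish on $\pd\CK$. Since $\pd\CK$ spans $\R^N$, we get $M=0$. So the density at an edge or a vertex keeps its initial value. The uniform convergence to a constant density, proved in \cite{DT} for smooth domains, cannot hold in general for these solutions.
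\end{remark}

\section{On re-entrant corners, a proof of Theorem \ref{thm:neg}}

Let $N=2$, and let $(r,\theta)$ be polar coordinates. Near $0$, the domain $\Omega$ coincides with $S=\{|\theta|<\omega/2\}$. Put $S_R=S\cap B_R$ and $\sigma=\pi/\omega<1$. We show that a solution with bounded density cannot contain the leading corner singularity $\Phi$. It then obeys a weighted estimate which $\Phi$ violates. Finally we choose data whose blow-ups converge to $\Phi$.

\subsection{The corner singularity}
The exponents $z$ of the homogeneous solutions of the Dirichlet problem for $L$ in $S$ are the non-zero roots of
$$\sin^2(z\omega)=b^2z^2\sin^2\omega,$$
and simple roots are algebraically simple eigenvalues \cite[Section 3.1]{KMR}. The strip $0\le\re z\le\sigma$ contains exactly one such root $\alpha$. It is simple, and $0<\alpha<\sigma$. To see this, put $z\omega=x+iy$. At a root, $\sin(z\omega)/(z\omega)$ is real with modulus $b|\sin\omega|/\omega\in(0,1)$. For $x=0$ this quotient is at least $1$. For $0<x\le\pi$ and $y\ne0$ it is not real, because $x\cot x<1<y\coth y$. For $y=0$ it decreases from $1$ to $0$ with non-zero derivative.

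Identify $\R^2$ with $\mathbb C$. The corresponding solution is
$$\Phi=ir^\alpha\bigl[b^{-1}e^{i\alpha\theta}+\alpha e^{i(2-\alpha)\theta}-(b^{-1}\cos\alpha\omega+\alpha\cos\omega)e^{-i\alpha\theta}\bigr].$$
Indeed $L\Phi=2\bar\pd\bigl[(2+\kappa)\pd\Phi+\kappa\overline{\pd\Phi}\bigr]=0$. Also $\Phi=0$ for $\theta=\pm\omega/2$, because $\sin\alpha\omega=-b\alpha\sin\omega$. Its divergence is
\begin{equation}\label{divPhi}
\dv\Phi=2\alpha(b^{-1}-1)r^{\alpha-1}\sin((1-\alpha)\theta),
\end{equation}
which is positive on the side $\theta=\omega/2$. Note that $r^{-\sigma}\nabla\Phi\notin L_2(S_1)$.

We use Kondrat'ev's theorem \cite{Kon} in its variational form (see \cite{Dau,KMR}). It is obtained by moving the line of the Mellin inversion from $\re z=0$ to $\re z=\sigma$.

\begin{lem}\label{lem:Kon}
Let $v\in H^1(S_2)$ vanish on the two sides, and let $Lv=\nabla p+f$ with $r^{-\sigma}p,\,f\in L_2(S_2)$. Then there is a number $\gamma$, depending linearly on $v$, such that
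$$|\gamma|+\|r^{-\sigma}\nabla(v-\gamma\Phi)\|_{L_2(S_1)}\le C\bigl(\|r^{-\sigma}p\|_{L_2(S_2)}+\|f\|_{L_2(S_2)}+\|\nabla v\|_{L_2(S_2)}\bigr).$$
\end{lem}

\subsection{Estimates of solutions with bounded density}
Let $(\rho,u)$ be a solution with bounded density on $(0,T)$, with $\rho_0=\rho_*$ and $u_0\in H_0^1$. Constants may now depend on the bounds of $\rho$. Put $p=P(\rho)-P(\rho_*)$.

The zero extension of $u$ belongs to $L_2(H^1(\R^2))$, and $u/\dist(\cdot,\pd\Omega)\in L_2(L_2)$ by Hardy's inequality. So the continuity equation holds across the boundary, and it can be renormalized \cite{DL}. Apply this to $\rho|p|^k$, $k\ge2$, and test with $W^k$, where $W>0$ is Lipschitz. Since $p$ is bounded and $p(0)=0$, we find
\begin{equation}\label{transp}
\|Wp(t)\|_k\le C\int_0^t\bigl\|W|\nabla u|+|u||\nabla W|\bigr\|_k\,d\tau.
\end{equation}
The same holds with $\rho-\rho_*$ in place of $p$.

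By Meyers' estimate (see \cite[Chapter V]{Gia}), there is $q>2$ such that $\|\nabla w\|_q\le C\|Lw\|_{W^{-1}_q}$ for $w\in H^1_0(\Omega)$. Let $1/m+1/q=1/2$. Functions in $W^1_{q'}$ with zero trace belong to $[L_2,H^1_0]_{2/q}$, so by duality
\begin{equation}\label{Meyers}
\|\nabla w\|_q\le C\|\nabla w\|_2^{2/q}\|Lw\|_2^{2/m}.
\end{equation}
Write $\|\cdot\|_{k,l}$ for the norm of $L_k(I;L_l(\Omega))$ on a time interval $I=(0,T')$. By the Gagliardo--Nirenberg inequality,
\begin{equation}\label{GN}
\|w\|_{q,m}+\|w\|_{m,q}\le C\bigl(\|w\|_{\infty,2}+\|\nabla w\|_{2,2}\bigr).
\end{equation}
In particular $\|u\|_{q,m}\to0$ as $T'\to0$.

\begin{lem}\label{lem:par}
Let $T'$ be small, $w_0\in H_0^1$ and $f\in L_2(I;L_2)$. Let $w\in L_\infty(I;L_2)\cap L_2(I;H^1_0)$ solve
$$\pd_t(\rho w)+\dv(\rho w\otimes u)-Lw=f,\qquad\rho w|_{t=0}=\rho_*w_0.$$
Then, with $C$ independent of $T'$,
$$\|\pd_tw\|_{2,2}+\|Lw\|_{2,2}+\|\nabla w\|_{\infty,2}+\|\nabla w\|_{m,q}\le C\bigl(\|\nabla w_0\|_2+\|f\|_{2,2}\bigr).$$
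\end{lem}

\begin{proof}
The equation $\rho\pd_tw'-Lw'=f$, $w'(0)=w_0$, has a solution obeying this estimate. To construct it, use Galerkin's method, test with $\pd_tw'$, and apply \eqref{Meyers}. The term $\rho u\cdot\nabla w'$ can be added by a Neumann series, since $\|u\cdot\nabla w'\|_{2,2}\le\|u\|_{q,m}\|\nabla w'\|_{m,q}$. By the continuity equation, the resulting $w'$ solves the same problem as $w$.

In the same way, for $\varphi\in L_2(I;L_2)$ we solve $\rho(\pd_t\psi+u\cdot\nabla\psi)+L\psi=\varphi$ with $\psi(T')=0$. By \eqref{GN}, $\rho(w-w')\otimes u\in L_2(I;L_2)$, so $\psi$ is an admissible test function for $w-w'$. Hence $\iint(w-w')\cdot\varphi=0$.
\end{proof}

Fix a smooth $\phi\ge0$ on $\R^2$ with $\phi=0$ on $B_2$ and $\phi(y)=|y|$ for $|y|\ge4$. For small $\ell>0$ put
$$E=e^{-\phi(x/\ell)},\qquad\tilde u=Eu,\qquad\tilde p=Ep,\qquad Y_0=\|\nabla(Eu_0)\|_2+\ell^{-1}\|Eu_0\|_2.$$

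\begin{prop}\label{prop:neg}
There are $\tau\in(0,1]$ and $C$ such that, for all small $\ell$ and on $I=(0,\tau\ell^2)$,
\begin{gather}
\|\pd_t\tilde u\|_{2,2}+\|\nabla\tilde u\|_{\infty,2}+\ell^{-1}\|\tilde u\|_{\infty,2}+\ell^{-2}\|E(\rho-\rho_*)\|_{\infty,2}\le CY_0,\label{neg1}\\
\|(\ell/r)^\sigma\nabla u\|_{L_2(S_\ell\times I)}\le C\ell Y_0.\label{neg2}
\end{gather}
\end{prop}

\begin{proof}
\emph{Step 1: lifting the pressure.}
In the spirit of \cite{Des,SWZ}, let $z(t)\in H_0^1$ solve $Lz=\nabla\tilde p$. Then $z(0)=0$ and $\|\nabla z\|_k\le C\|\tilde p\|_k$ for $k=2,q$. We claim that
\begin{equation}\label{zt}
\|\pd_tz\|_2\le C\bigl(\|\nabla\tilde u\|_2+\ell^{-1}\|\tilde u\|_2\bigr).
\end{equation}
The renormalized equation gives $\pd_t\tilde p=-\dv(p\tilde u)+O(|\nabla\tilde u|+\ell^{-1}|\tilde u|)$. For $g\in L_2$, let $h\in H^1_0$ solve $Lh=g$. Then $\int z\cdot g=-\int\tilde p\dv h$. With $d=\dist(\cdot,\pd\Omega)$, interior regularity gives $\|\nabla h\|_2+\|d\nabla^2h\|_2\le C\|g\|_2$, and Hardy's inequality gives $\|\tilde u/d\|_2\le C\|\nabla\tilde u\|_2$. These bounds allow us to test the equation for $\tilde p$ with $\dv h$, after cutting off near $\pd\Omega$. They yield \eqref{zt}.

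\emph{Step 2: proof of \eqref{neg1}.}
The function $w=\tilde u-z$ solves the problem of Lemma \ref{lem:par} with $w_0=Eu_0$ and
$$|f|\le C\bigl(\ell^{-1}|\nabla\tilde u|+\ell^{-2}|\tilde u|+\ell^{-1}|u||\tilde u|+\ell^{-1}|\tilde p|+|\pd_tz|+|u||\nabla z|\bigr).$$
By \eqref{class}, \eqref{GN} and Step 1, $f\in L_2(I;L_2)$. Hence
$$Y=\|\pd_t\tilde u\|_{2,2}+\|Lw\|_{2,2}+\|\nabla\tilde u\|_{\infty,2}+\|\nabla\tilde u\|_{m,q}+\ell^{-1}\|\tilde u\|_{\infty,2}$$
is finite. From \eqref{GN}, from \eqref{transp} with $W=E$, and from \eqref{zt}, we get in turn
$$\|\tilde u\|_{m,q}\le C\ell Y,\qquad\|\tilde p\|_{\infty,2}+\|\tilde p\|_{m,q}\le C\ell^2Y,\qquad\|\pd_tz\|_{2,2}\le C\ell Y.$$
So $\|f\|_{2,2}\le C(\sqrt\tau+\|u\|_{q,m}+\ell)Y$. Also $\ell^{-1}\|\tilde u\|_{\infty,2}\le Y_0+\sqrt\tau\,Y$. Lemma \ref{lem:par} now gives
$$Y\le CY_0+C\bigl(\sqrt\tau+\|u\|_{q,m}+\ell\bigr)Y.$$
Fix $\tau$ small. Then $Y\le CY_0$ for all small $\ell$. Together with \eqref{transp}, this proves \eqref{neg1}.

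\emph{Step 3: the singular coefficient vanishes.}
On $S_{2\ell}$ we have $Lu=\nabla p+Lw$, and $r^{-\sigma}p\in L_\infty(I;L_2)$ because $\sigma<1$. By Lemma \ref{lem:Kon}, $u=\gamma(t)\Phi+u'$ on $S_\ell$, with $\gamma\in L_2(I)$ and $r^{-\sigma}\nabla u'\in L_2(S_\ell\times I)$. We show that $\gamma=0$.

Let $\theta'=\omega/2-\theta$. By \eqref{divPhi}, near $\theta'=0$ the radial and angular components of $\Phi$ are $O(r^\alpha\theta')$ and $-r^\alpha(k\theta'+O(\theta'^2))$, with $k>0$. Take $0\le\chi\in C_0^\infty(1/2,1)$, $\chi\ne0$, and put $\psi=\chi(r)(1-\theta'/\eta)_+$. For $\theta'<\eta$,
$$\Phi\cdot\nabla\psi=-kr^{\alpha-1}\chi(r)\,\theta'/\eta+O(\eta).$$
For any function $\varrho$ lying between the two bounds of $\rho$, it follows that $\int_S\varrho\,\Phi\cdot\nabla\psi\le-c\eta+C\eta^2$. We fix $\eta$ so that this is negative. Let $\psi_h=\psi(\cdot/h)$ with $h<\ell$. The continuity equation and Poincar\'e's inequality for $u'$ give
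$$\frac d{dt}\int\rho\psi_h=\int\rho u\cdot\nabla\psi_h=-h^{1+\alpha}\gamma(t)k_h(t)+O\bigl(h^{1+\sigma}\|r^{-\sigma}\nabla u'(t)\|_{L_2(S_\ell)}\bigr),$$
where $c\le k_h(t)\le C$. On the other hand, $\int\rho\psi_h=O(h^2)$. Since $\alpha<\sigma<1$, we see that $\gamma k_h\to0$ in distributions as $h\to0$. A weak-$*$ limit $k_0\ge c$ of $k_h$ satisfies $\gamma k_0=0$. So $\gamma=0$.

\emph{Step 4: proof of \eqref{neg2}.}
Let $W=\max(1,(\ell/r)^\sigma)$ and $Z=\|W\nabla\tilde u\|_{2,2}$. By Step 3, $Z$ is finite. Lemma \ref{lem:Kon} at scale $\ell$ and Step 2 give
$$Z\le C\bigl(\|W\tilde p\|_{2,2}+\ell\|Lw\|_{2,2}+\|\nabla\tilde u\|_{2,2}\bigr)\le C\bigl(\|W\tilde p\|_{2,2}+\ell Y_0\bigr).$$
Apply \eqref{transp} with the weights $E\min(W,n)$ and let $n\to\infty$. On $S_\ell$, Poincar\'e's inequality on arcs bounds $\|W\tilde u/r\|_2$ by $C\|W\nabla\tilde u\|_2$. We obtain $\|W\tilde p\|_{2,2}\le C\ell^2(Z+\ell Y_0)$. For small $\ell$ this gives $Z\le C\ell Y_0$.
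\end{proof}

\subsection{A proof of Theorem \ref{thm:neg}}
Extend $\Phi$ by zero outside $S$. Let $\mathcal O_n$ be the set of those $u_0\in\mathcal C$ for which there are $\ell<1/n$ and $\epsilon\in(0,1]$ with
$$\bigl\|e^{-\phi}\bigl(\epsilon^{-1}u_0(\ell\,\cdot)-\Phi\bigr)\bigr\|_{H^1(\R^2)}<1/n.$$
This set is open. To see that it is dense, recall that $C_0^\infty(\Omega)$ is dense in $\mathcal C$, and take $u_0\in C_0^\infty(\Omega)$. Since $e^{-\phi}\Phi\in H_0^1(S)$, there is $\Phi_n\in C_0^\infty(S)$ with $\|e^{-\phi}(\Phi_n-\Phi)\|_{H^1}<1/n$. Put $\epsilon=e^{-1/\sqrt\ell}$. As $\ell\to0$, the field $u_0+\epsilon\Phi_n(\cdot/\ell)$ tends to $u_0$ in $\mathcal C$. For small $\ell$ it belongs to $\mathcal O_n$, because $\|e^{-\phi}u_0(\ell\,\cdot)\|_{H^1}=O(e^{-c/\ell})$. By Baire's theorem, $\mathcal B=\bigcap_n\mathcal O_n$ is a dense $G_\delta$ set.

Let $u_0\in\mathcal B$, with associated sequences $\ell_n\to0$ and $\epsilon_n\le1$. Suppose that a solution with bounded density exists. Put
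$$U_n(y,t)=\epsilon_n^{-1}u(\ell_ny,\ell_n^2t),\qquad\rho_n(y,t)=\rho(\ell_ny,\ell_n^2t),\qquad0<t<\tau.$$
These functions satisfy
$$\pd_t(\rho_nU_n)+\epsilon_n\ell_n\dv(\rho_nU_n\otimes U_n)-LU_n+\frac{\ell_n}{\epsilon_n}\nabla P(\rho_n)=0.$$
At the scale $\ell_n$ we have $Y_0\le C\epsilon_n$. By \eqref{neg1}, $e^{-\phi}U_n$ is bounded in $H^1(0,\tau;L_2)\cap L_\infty(0,\tau;H^1)$, and $e^{-\phi}(\rho_n-\rho_*)=O(\epsilon_n\ell_n)$ in $L_\infty(0,\tau;L_2)$. Hence the convection and pressure terms tend to zero in distributions. A weak limit $V$ of $U_n$ vanishes outside $S$, satisfies the same bounds, and solves
$$\rho_*\pd_tV=LV\ \text{ in }S\times(0,\tau),\qquad V(0)=\Phi.$$
The function $\Phi$ is a stationary solution of this problem. Testing the difference with $e^{-2\phi}(V-\Phi)$ and using Gronwall's lemma, we get $V=\Phi$.

By \eqref{neg2}, $r^{-\sigma}\nabla U_n$ is bounded in $L_2(S_1\times(0,\tau))$. So $r^{-\sigma}\nabla\Phi\in L_2(S_1)$, which is false because $\alpha<\sigma$. \qed

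\end{document}
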